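\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bH}{\mathbf H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\gen}{\mathrm{gen}}

\begin{document}

\title[Symplectic reduction and positivity]{Symplectic reduction and positivity of multiplicities for finite reductive groups}
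\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20C33; Secondary 14L24, 20G40, 53D20}

\begin{abstract}
Let $H$ be a reductive subgroup of a connected reductive group $G$ over a finite field of large characteristic, and let $S$ be a symplectic representation of $H$. The representation of $G(\mathbb F_q)$ induced from the Weil representation of $S$ quantizes a Hamiltonian space $M$. The theta correspondence, the basic Gan--Gross--Prasad problems and all restriction and tensor product problems are of this form. We prove that the multiplicity of a Deligne--Lusztig character in this representation is the trace of Frobenius on the cohomology of symplectic reductions of fixed loci in $M$, and that this cohomology is pure and of Tate type. No sphericity is assumed. It follows that, over suitable fields, multiplicities of uniform almost characters are polynomials in $q$ with non-negative integer coefficients. This extends Letellier's positivity theorem for tensor products from $\GL_n$ to arbitrary branching problems, and Kac's positivity for orbit counts from quivers to arbitrary representations of reductive groups.
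\end{abstract}

\maketitle

\section{Introduction}

\subsection{Branching problems over finite fields}
Let $G$ be a connected reductive group over a finite field $k=\mathbb F_q$ of characteristic $p$, with Frobenius map $F$. Let $H\subset G$ be a reductive subgroup and $S$ a symplectic representation of $H$, with Weil representation $\omega_S$. Many questions about $G(k)$ ask for the decomposition of $\operatorname{Ind}_{H(k)}^{G(k)}\omega_S$. For example:
\begin{itemize}
\item $G=H=\Sp(V)\times\SO(V')$ and $S=V\otimes V'$ give the theta correspondence;
\item $\SO_n\subset\SO_{n+1}\times\SO_n$ with $S=0$, and $\Sp(V)\subset\Sp(V)^2$ with $S=V$, give the basic Bessel and Fourier--Jacobi cases of the Gan--Gross--Prasad problem;
\item a diagonal subgroup with $S=0$ gives tensor product multiplicities.
\end{itemize}

Wang \cite{Wa} constructs a canonical Jordan decomposition for symplectic and orthogonal groups. He shows that, together with Alvis--Curtis duality, it exchanges the multiplicities in the first two examples. This is a finite field case of the relative Langlands duality of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}. In that program a branching problem is the quantization of a Hamiltonian space, and its solution should be visible in the geometry of that space.

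The evidence over finite fields comes from hyperspherical spaces. Multiplicities of Deligne--Lusztig characters were computed by Srinivasan \cite{Sr} for dual pairs, by Lusztig \cite{Lu3} for symmetric spaces, by Reeder \cite{Re} and Liu--Ma--Shi \cite{LMS} for the Gan--Gross--Prasad problem, and by Shi \cite{Shi} for spherical varieties. Further examples, and related representations of Weyl groups, appear in \cite{FGT,MQYZ,SW}. In these cases the multiplicities are bounded independently of $q$; see \cite{AA,She}.

For a general triple $(G,H,S)$ they grow with $q$, and the cases that are well understood come from quivers. Hausel, Letellier and Rodriguez-Villegas expressed generic tensor product multiplicities for $\GL_n(k)$ through quiver varieties \cite{HLR1}, and proved Kac's positivity conjecture \cite{HLR2}. Letellier \cite{Le2} proved that tensor product multiplicities of unipotent characters of $\GL_n(k)$ are polynomials with non-negative coefficients, and Scognamiglio \cite{Sc} treated split semisimple characters. For other groups, Nam \cite{Nam} relates certain tensor product multiplicities to additive character varieties. Here we give one formula, and one positivity theorem, for all triples.

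\subsection{Hamiltonian spaces and their quantization}\label{sec:setup}
We start from a triple $(G,H,S)$ over a number field $K$, where $H$ may be disconnected. Fix a maximal torus $T\subset G$, with Weyl group $W$. Fix an odd prime $\ell$, an isomorphism $\Ql\cong\mathbb C$, and a model of these data over $R=\mathcal O_K[1/N]$. The integer $N$ is a sufficiently divisible multiple of $2\ell$ (Section \ref{sec:p}). The field $k$ is any finite field with a homomorphism $R\to k$, and $\psi$ is a nontrivial additive character of $k$.

Put $X=G/H$, and let $\cS=G\times^HS$, a symplectic vector bundle on $X$. A point $x\in X$ has a stabilizer $H_x$, a fibre $\cS_x$, and a quadratic moment map $\mu_x:\cS_x\to\fh_x^*$. The Hamiltonian space of the triple is
\[
M=\{(x,v,\zeta)\ :\ x\in X,\ v\in\cS_x,\ \zeta\in\fg^*,\ \zeta|_{\fh_x}=\mu_x(v)\},\qquad\mu(x,v,\zeta)=\zeta .
\]
Its quantization is the representation
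\[
\Pi=\bigoplus_{x\in X(k)/G(k)}\operatorname{Ind}_{H_x(k)}^{G(k)}\omega_{\cS_x}.
\]
If $H$ is connected, then $\Pi=\operatorname{Ind}_{H(k)}^{G(k)}\omega_S$.

In Section \ref{sec:strata} we attach to $M$ a finite set $\Sigma$ of \emph{strata}. A stratum $\sigma$ consists of a coset $C$ of a subtorus $A_C\subset T$ and a connected component $M_\sigma$ of the fixed locus $M^C$. If $G_C$ is the connected centralizer of $C$, then $M_\sigma$ is a Hamiltonian space for $G_C/A_C$, with moment map $\mu_\sigma$. Its reduction
\[
Y_\sigma=[\mu_\sigma^{-1}(\eta)/(T/A_C)]
\]
at a generic $\eta\in(\ft/\fa_C)^*$ is either empty or a smooth Deligne--Mumford stack of even dimension $2d_\sigma$. We also let $\beta_\sigma\in X^*(A_C)$ be the sum of one weight from each pair $\{\alpha,-\alpha\}$ of nonzero weights of $A_C$ on $\cS_x$, for $x$ in the image of $M_\sigma$. Weights are counted with multiplicity, and $\beta_\sigma$ is well defined modulo $2$.

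\subsection{Main results}
An element $s$ of the dual torus $T^\vee$, of finite order prime to $p$, defines a Kummer local system $\cL_s$ on $T$. If $\phi\in WF$ fixes $\cL_s$, the trace function of $\cL_s$ is a character of $T^\phi$. We write $R_\phi(s)$ for the corresponding Deligne--Lusztig character of $G(k)$. Every Deligne--Lusztig character has this form.

\begin{theorem}\label{thm1}
The stacks $Y_\sigma$ have no odd cohomology. For each $s$ there are spaces $\Lambda_\sigma(s)$ of dimension at most one, and an action of the stabilizer of $\cL_s$ in $W\rtimes\langle F\rangle$ on
\[
\bH^j(s)=\bigoplus_{\sigma\in\Sigma}\Lambda_\sigma(s)\otimes H_c^{2d_\sigma+2j}(Y_\sigma,\Ql)(d_\sigma)\qquad(j\ge0),
\]
with the following properties.
\begin{enumerate}
\item For every $\phi\in WF$ fixing $\cL_s$,
\[
\langle\Pi,R_\phi(s)\rangle=\sum_{j\ge0}\tr(\phi,\bH^j(s)).
\]
\item The eigenvalues of $\phi$ on $\bH^j(s)$ are $q^j$ times roots of unity.
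\item $\Lambda_\sigma(s)\ne0$ if and only if the image of $s$ in $A_C^\vee$ is $\beta_\sigma(-1)$.
\end{enumerate}
\end{theorem}

Thus quantization commutes with reduction, provided that the reductions of the fixed loci are included. The dual group decides, through (3), which of them contribute to a given Lusztig series.

Suppose now that $T$ is split and $F$ fixes $\cL_s$. Let $W_s$ be the stabilizer of $s$ in $W$. For an irreducible representation $E$ of $W_s$, the uniform almost character is
\[
R_{s,E}=\frac1{|W_s|}\sum_{w\in W_s}\tr(w,E)\,R_{wF}(s).
\]
For $G=\GL_n$ these are the irreducible characters with split semisimple parameter, and for $s=1$ they are the unipotent characters.

\begin{theorem}\label{thm2}
Fix $s\in T^\vee$ of finite order. After enlarging $K$ and $N$, the following holds. For every $E$ there is a polynomial $P_{s,E}$ with non-negative integer coefficients such that, for every finite field $k$ over $R$,
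\[
\langle\Pi,R_{s,E}\rangle=P_{s,E}(q).
\]
The coefficient of $q^j$ is the multiplicity of $E$ in $\bH^j(s)$.
\end{theorem}

The fields in this theorem include the prime fields for a set of primes of positive density, and all extensions of $\mathbb F_p$ of sufficiently divisible degree for almost every $p$. Some condition is needed: the number of orbits of $k^\times$ acting on $k$ through $a\mapsto a^3$ depends on $q$ modulo $3$. In the two corollaries below, $k$ is as in Theorem \ref{thm2}.

\begin{corollary}\label{cor1}
Each of the following is a polynomial in $q$ with non-negative integer coefficients.
\begin{enumerate}
\item $\langle(R_{s,E}\circ f)\otimes\omega_S,\,R_{s',E'}\rangle_{H(k)}$, for any homomorphism $f:H\to G$ of connected reductive groups and any symplectic representation $S$ of $H$, possibly zero.
\item $\langle R_{s_1,E_1}\otimes\cdots\otimes R_{s_r,E_r},1\rangle_{G(k)}$, for any connected reductive group $G$. If all $s_i=1$, the constant term is at least $\dim(E_1\otimes\cdots\otimes E_r)^W$.
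\item The number of orbits of $G(k)$ on $V(k)$, for any representation $V$ of a connected reductive group $G$.
\end{enumerate}
\end{corollary}

For $G=\GL_n$ and $s_i=1$, part (2) is the positivity theorem of \cite{Le2}. For the representation space of a quiver, part (3) follows from Kac's conjecture \cite{Kac,HLR2}.

The next corollary concerns irreducible characters, including the non-uniform ones. Let $\operatorname{Supp}(M)\subset T^\vee$ be the union, over the strata with $Y_\sigma\neq\emptyset$, of the fibres of $T^\vee\to A_C^\vee$ over $\beta_\sigma(-1)$. It is a finite union of cosets of subtori.

\begin{corollary}\label{cor2}
\begin{enumerate}
\item The geometric Lusztig series of $s$ contains a constituent of $\Pi$ if and only if $s\in\operatorname{Supp}(M)$. The condition is necessary over every field allowed in Theorem \ref{thm1}.
\item Suppose that $G$ has connected centre. Let $\mathcal F$ be a Lusztig family in the series of $s$, with special representation $E$, that does not involve an exceptional family of type $E_7$ or $E_8$. Then some member of $\mathcal F$ occurs in $\Pi$ if and only if $P_{s,E}\ne0$. In that case the largest multiplicity of a member of $\mathcal F$ lies between two positive constant multiples of $q^{\deg P_{s,E}}$.
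\end{enumerate}
\end{corollary}

The results have three limitations. The characteristic is assumed large. Exact multiplicities are obtained for uniform class functions, which include all irreducible characters of general linear and unitary groups; for non-uniform characters we obtain only Corollary \ref{cor2}. Finally, we do not treat Whittaker twists, and we do not construct a Hamiltonian space dual to $M$.

We briefly describe the proof. The character formula writes a multiplicity as a sum over $T(k)$. Fourier transform writes the number of points of $Y_\sigma$ as a sum over a Cartan subalgebra. Both sums are built from the same unipotent terms, and M\"obius inversion on the poset of strata converts one into the other. The Weil character introduces signs, and we show that these agree with the signs of the Gauss sums on the Lie algebra. Purity comes from degenerating $Y_\sigma$ to a smooth stack that contracts to a projective variety.

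The use of Fourier transform, generic moment map fibres and a Weyl group action follows the treatment of quivers in \cite{CV,HLR1,HLR2}. The degeneration argument is modelled on Nakajima's appendix to \cite{CV}. Related arguments for $G$-bundles are due to Jakob and Yun \cite{JY}. Our sum over strata replaces the plethystic exponential in \cite{Le2,Sc}, and is similar in form to the cohomological integrality theorem of \cite{BDIKP}.

Section \ref{sec:prelim} collects the character formulas that we need, and Section \ref{sec:strata} defines the strata. The multiplicity formula is proved in Section \ref{sec:formula}, and the results on cohomology in Section \ref{sec:coh}. Section \ref{sec:proofs} completes the proofs and gives an example.

\section{Weil representations and Deligne--Lusztig characters}\label{sec:prelim}

\subsection{The characteristic}\label{sec:p}
The variety $\cS$ is affine. Choose a closed equivariant embedding of $\cS$ in a representation $\mathbb E$ of $G$ over $K$, and view $X$ as the zero section of $\cS$. Let $\Delta\subset X^*(T)$ consist of the roots of $G$ and the weights of $\mathbb E$. This finite set is stable under $W$ and $F$.

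We choose $N$ so that these objects have good reduction and the following hold.
\begin{enumerate}
\item[(a)] For every $\Delta'\subset\Delta$, the group $X^*(T)/\mathbb Z\Delta'$ has no $p$-torsion.
\item[(b)] The exponential is an equivariant bijection from nilpotent to unipotent elements. It is compatible with $H$, with Borel subgroups, and with the representations $S$, $\mathbb E$ and $\fg^*$.
\item[(c)] The standard results on reductive Lie algebras in large characteristic, including those in Section \ref{sec:DL}, hold for the groups attached to the strata. There are finitely many such groups up to conjugacy.
\item[(d)] $p$ is large compared with $\dim S$, the rank of $G$ and the number of layers in Section \ref{sec:layers}.
\end{enumerate}
Varieties are considered over $\bar k$ unless a field is indicated.

\subsection{The Weil character}
Let $\xi$ be the quadratic character of $k^\times$. Let $V$ be a symplectic space of dimension $2m$ over $k$, with moment map $\langle\mu_V(v),y\rangle=\frac12\langle yv,v\rangle$. For $y\in\mathfrak{sp}(V)(k)$ put
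\[
\gamma(y|V)=q^{-m}\sum_{v\in V(k)}\psi\bigl(\tfrac12\langle yv,v\rangle\bigr).
\]
For $t\in\Sp(V)(k)$ without nonzero fixed vectors, and for invertible $y$, put
\[
\kappa(t|V)=\xi\bigl((-1)^m\det(1-t)\bigr),\qquad\kappa(y|V)=\xi\bigl((-1)^m\det y\bigr).
\]
We write $V^t$ for the fixed space of $t$ and $V^y$ for the kernel of $y$.

\begin{lemma}\label{lem:weil}
Let $t$ and $y$ be semisimple, and let $n$ be a nilpotent element commuting with $t$, respectively with $y$. Then
\begin{align*}
\tr\omega_V(t\exp n)&=\kappa(t|V/V^t)\,\gamma(n|V^t),\\
\gamma(y+n|V)&=\kappa(y|V/V^y)\,\gamma(n|V^y).
\end{align*}
\end{lemma}

There are two sign conventions for the Heisenberg group, which differ by $\psi\mapsto\psi^{-1}$. We use the one for which the first formula holds as written.

\begin{proof}
All terms are multiplicative in orthogonal sums. If $g$ has no nonzero fixed vector, then $\tr\omega_V(g)=\kappa(g|V)$ by \cite{Th}, and this depends only on the semisimple part of $g$.

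For the first formula it remains to take $t=1$. Let $U$ be a maximal unipotent $k$-subgroup of $\Sp(V)$ containing $\exp n$, and let $L$ be the Lagrangian that it preserves. In the Schr\"odinger model, the representation of $U\ltimes\mathrm{Heis}(V)$ is induced from the character of $U\ltimes(L\times k)$ that is $\psi$ on $k$ and trivial on $U$ and $L$. It is therefore the Kirillov representation of the coadjoint orbit $\{(\mu_V(v),v,1):v\in V\}$. Kirillov's character formula, which applies by (d), gives $\tr\omega_V(\exp n)=\gamma(n|V)$.

The second formula follows by evaluating the Gauss sum of a nondegenerate quadratic form, since $\det(y+n)=\det y$ on $V/V^y$.
\end{proof}

A maximal $k$-torus $T'$ of $\Sp(V)$ gives an orthogonal decomposition $V=\bigoplus V_i$ into pieces of two kinds. Let $k_d$ be the extension of $k$ of degree $d$.
\begin{itemize}
\item $V_i=k_d\oplus k_d$, with $k_d^\times$ acting by $(t,t^{-1})$. Put $\epsilon_i=1$.
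\item $V_i=k_{2d}$, with the elements of norm one over $k_d$ acting by multiplication. Put $\epsilon_i=-1$.
\end{itemize}
Let $\chi_i$ be the quadratic character of the $i$th cyclic factor of $T'(k)$. The first assertion below is a form of G\'erardin's formula \cite{Ge}.

\begin{lemma}\label{lem:ger}
If $t\in T'(k)$ is nontrivial on $V_i$, then $\kappa(t|V_i)=\epsilon_i\chi_i(t)$. If $y\in\operatorname{Lie}T'(k)$ is nonzero on $V_i$, then $\kappa(y|V_i)=\epsilon_i$.
\end{lemma}

\begin{proof}
The two signs are the values of the quadratic character of $k_d^\times$ at $t+t^{-1}-2$ and at $y^2$. For the first kind, $t+t^{-1}-2=(t-1)^2/t$ and $y\in k_d$.

For the second kind, $y$ has trace zero over $k_d$, so $y^2$ is not a square in $k_d$. Write $t=r^2$ with $r\in k_{2d}$. The norm of $r$ is $\chi_i(t)$, and $t+t^{-1}-2=(r-r^{-1})^2$. The element $r-r^{-1}$ lies in $k_d$ if this norm is $-1$, and has trace zero if it is $1$.
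\end{proof}

\subsection{Deligne--Lusztig characters and Fourier transform}\label{sec:DL}
Let $T$ be any $F$-stable maximal torus, let $Q_T^G$ be its Green function, and put $\epsilon_G=(-1)^{\operatorname{rank}_kG}$. Write $G_t$ and $G_y$ for connected centralizers. By the character formula \cite[Theorem 4.2]{DL}, every class function $f$ on $G(k)$ satisfies
\begin{equation}\label{eq:DL}
\langle f,R_T^\theta\rangle=\sum_{t\in T(k)}\frac{\theta(t)^{-1}}{|G_t(k)|}\sum_nQ_T^{G_t}(\exp n)\,f(t\exp n),
\end{equation}
where $n$ runs over the nilpotent elements of $\fg_t(k)$.

Let $\nu$ be the number of positive roots, and let $\eta\in\ft^*(k)$ be regular. By Springer and Kazhdan \cite{Sp1,Kaz} (see also \cite{Le1}), the Fourier transform of the orbit $G(k)\eta$ is $\epsilon_G\epsilon_Tq^\nu$ times the function on $\fg(k)$ given by the same character formula, with $\psi\circ\eta$ in place of $\theta$. Hence every invariant function $\Phi$ on $\fg(k)$ satisfies
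\begin{multline}\label{eq:SK}
\frac1{|G(k)|}\sum_{z\in\fg(k)}\Phi(z)\sum_{\zeta\in G(k)\eta}\psi(-\langle\zeta,z\rangle)\\
=\epsilon_G\epsilon_Tq^\nu\sum_{y\in\ft(k)}\frac{\psi(-\langle\eta,y\rangle)}{|G_y(k)|}\sum_nQ_T^{G_y}(\exp n)\,\Phi(y+n),
\end{multline}
where $n$ runs over the nilpotent elements of $\fg_y(k)$.

If $T$ is split, then $Q_T^G(u)$ is the number of rational points of the Springer fibre of $u$. Springer fibres have no odd cohomology, and the eigenvalues of Frobenius on their $H^{2i}$ are $q^i$ times roots of unity \cite[\S24]{Lu2}.

\section{Strata and their symplectic reductions}\label{sec:strata}

\subsection{Layers}\label{sec:layers}
A \emph{layer} is a connected component of $\bigcap_{\alpha\in\Delta'}\ker\alpha$ for some $\Delta'\subset\Delta$. A layer $C$ is a coset of a subtorus $A_C$, with Lie algebra $\fa_C$. Put $\Delta_C=\{\alpha\in\Delta:\alpha|_C=1\}$.

Every $t\in T$ lies in a smallest layer $C(t)$, and $\Delta_{C(t)}=\{\alpha\in\Delta:\alpha(t)=1\}$. By the choice of $\Delta$,
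\begin{equation}\label{eq:fix}
G_t=G_{C(t)},\qquad X^t=X^{C(t)},\qquad\cS^t=\cS^{C(t)}.
\end{equation}
Let $C^\circ=\{t\in C:C(t)=C\}$, a dense open subset of $C$.

There is an infinitesimal version of this. The layers containing $C$ are the sets $C\cdot A'$, where $A'$ is the identity component of the common kernel of a subset of $\Delta_C$. By (a), for $y\in\ft/\fa_C$ there is a smallest layer $C(y)\supset C$ with $y\in\fa_{C(y)}/\fa_C$, and
\[
\Delta_{C(y)}=\{\alpha\in\Delta_C:d\alpha(y)=0\}.
\]
So the connected centralizer of $y$ in $G_C$ is $G_{C(y)}$, and the zero loci of $y$ on $X^C$ and $\cS^C$ are $X^{C(y)}$ and $\cS^{C(y)}$.

\subsection{Strata}
The variety $X^C$ is smooth, with tangent space $\fg_C/(\fg_C\cap\fh_x)$ at $x$. Its connected components are therefore $G_C$-orbits. The stabilizer $G_C\cap H_x$ is open in the centralizer of $C$ in $H_x$, so it is reductive.

\begin{definition}
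A \emph{stratum} is a pair $\sigma=(C,Z)$, where $C$ is a layer and $Z$ is a connected component of $X^C$. We write $(C,Z)\le(C',Z')$ if $C\subset C'$ and $Z'\subset Z$. The finite poset of strata is denoted by $\Sigma$, and the subset of $F$-stable strata by $\Sigma^F$.
\end{definition}

If $\sigma'=(C',Z')$ is a stratum and $C\subset C'$ is a layer, there is exactly one stratum $\sigma\le\sigma'$ with layer $C$. It is $F$-stable if $\sigma'$ and $C$ are.

The group $G_C/A_C$, its homogeneous space $Z$ and the symplectic bundle $\cS^C|_Z$ are again data as in Section \ref{sec:setup}. Let $M_\sigma$ be their Hamiltonian space, with moment map $\mu_\sigma$. It is the component of $M^C$ over $Z$. With $B_C$ a Borel subgroup of $G_C$, put
\[
d_\sigma=\tfrac12\dim M_\sigma-\dim(B_C/A_C).
\]

An element $\eta\in(\ft/\fa_C)^*$ is \emph{generic} if it is regular for $G_C/A_C$ and is nonzero on $\fa_{C'}/\fa_C$ for every layer $C'\supsetneq C$. The set $\ft_\sigma^{\gen}$ of generic elements is the complement of finitely many proper subspaces. By (d), it has a rational point when $\sigma$ is $F$-stable. For generic $\eta$ put
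\[
Y_{\sigma,\eta}=[\mu_\sigma^{-1}(\eta)/(T/A_C)].
\]
For rational $\sigma$ and $\eta$ we write $|Y_{\sigma,\eta}(k)|=|\mu_\sigma^{-1}(\eta)(k)|/|(T/A_C)(k)|$.

\subsection{Signs}
The next lemma says that the signs in the two formulas of Lemma \ref{lem:weil} change in the same way from one stratum to another. By Lang's theorem, $C(k)$ and $Z(k)$ are nonempty for $(C,Z)\in\Sigma^F$.

\begin{lemma}\label{lem:signs}
Let $\sigma'=(C',Z')\in\Sigma^F$ and $x\in Z'(k)$.
\begin{enumerate}
\item Let $\sigma=(C,Z)\le\sigma'$ be $F$-stable, and let $y\in\fa_{C'}(k)$ be invertible on $\cS_x^C/\cS_x^{C'}$. The sign
\[
\epsilon(\sigma,\sigma')=\kappa(y|\cS_x^C/\cS_x^{C'})
\]
is independent of $x$ and $y$. For $\sigma\le\sigma'\le\sigma''$ in $\Sigma^F$ we have $\epsilon(\sigma,\sigma'')=\epsilon(\sigma,\sigma')\epsilon(\sigma',\sigma'')$.
\item There is a function $\kappa_{\sigma'}:C'(k)\to\{\pm1\}$, transforming by a character under $A_{C'}(k)$, such that for every $\sigma$ as in (1) and every $t\in C^\circ(k)$,
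\[
\kappa(t|\cS_x/\cS_x^C)=\epsilon(\sigma,\sigma')\,\kappa_{\sigma'}(t).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Z'$ is one $G_{C'}$-orbit, the determinants involved do not depend on $x$. Since $C'=C\cdot A_{C'}$, the torus $A_{C'}$ has no zero weight on $\cS_x^C/\cS_x^{C'}$, so $y$ exists by (a) and (d).

Let $V=\cS_x/\cS_x^{C'}$. The centralizer of $C'$ in $\Sp(V)$ is a product of general linear and symplectic groups, and its centre contains the image of $C'$. An $F$-stable maximal torus $T'$ of this centralizer is thus a maximal torus of $\Sp(V)$ containing the image of $C'$. Let $V=\bigoplus_{i\in I}V_i$ be its decomposition. For $F$-stable $C\subset C'$, the space $V^C$ is the sum of the $V_i$ with $i$ in some subset $I_C$.

By Lemma \ref{lem:ger}, $\epsilon(\sigma,\sigma')=\prod_{i\in I_C}\epsilon_i$, which is independent of $y$. For a chain $\sigma\le\sigma'\le\sigma''$, all three signs can be computed with the torus $T'$ chosen for $\sigma''$. This gives the product formula.

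For (2), put $\kappa_{\sigma'}(t)=\prod_{i\in I}\epsilon_i\chi_i(t)$. If $t\in C^\circ(k)$, then $t$ is trivial on $V_i$ exactly when $i\in I_C$. Hence
\[
\kappa(t|\cS_x/\cS_x^C)=\prod_{i\notin I_C}\epsilon_i\chi_i(t)=\kappa_{\sigma'}(t)\prod_{i\in I_C}\epsilon_i.\qedhere
\]
\end{proof}

\section{The multiplicity formula}\label{sec:formula}

In this section $T$ is any $F$-stable maximal torus of $G$. The set $\Delta$ is transported to it by conjugation. For a character $\theta$ of $T(k)$ and $\sigma=(C,Z)\in\Sigma^F$, put
\[
c_\sigma(\theta)=\frac1{|C(k)|}\sum_{t\in C(k)}\theta(t)^{-1}\kappa_\sigma(t).
\]
This is a root of unity if $\theta^{-1}\kappa_\sigma$ is constant on $C(k)$, and is zero otherwise.

\begin{theorem}\label{thm:count}
For each $\sigma\in\Sigma^F$ choose $\eta_\sigma\in\ft_\sigma^{\gen}(k)$. Then
\[
\langle\Pi,R_T^\theta\rangle=\sum_{\sigma=(C,Z)\in\Sigma^F}c_\sigma(\theta)\,\epsilon_{G_C}\epsilon_T\,q^{-d_\sigma}\,|Y_{\sigma,\eta_\sigma}(k)|.
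\]
\end{theorem}

For $\sigma=(C,Z)\in\Sigma^F$ define the unipotent term
\begin{equation}\label{eq:u}
u(\sigma)=\frac1{|G_C(k)|}\sum_{(x,n)}Q_T^{G_C}(\exp n)\,\gamma(n|\cS_x^C),
\end{equation}
where $x\in Z(k)$ and $n\in(\fg_C\cap\fh_x)(k)$ is nilpotent. By descending induction on $\Sigma^F$, there are unique numbers $b(\sigma)$ such that
\begin{equation}\label{eq:mobius}
u(\sigma)=\sum_{\sigma'\in\Sigma^F,\ \sigma'\ge\sigma}\epsilon(\sigma,\sigma')\,b(\sigma').
\end{equation}
Since $|C(k)|=|A_C(k)|$, the theorem follows from the next two propositions.

\subsection{The sum over the torus}

\begin{proposition}
We have
\[
\langle\Pi,R_T^\theta\rangle=\sum_{\sigma\in\Sigma^F}b(\sigma)\sum_{t\in C(k)}\theta(t)^{-1}\kappa_\sigma(t).
\]
\end{proposition}

\begin{proof}
The character of $\Pi$ at $g$ is the sum of $\tr\omega_{\cS_x}(g)$ over the points $x\in X(k)$ fixed by $g$. Let $t\in T(k)$, put $C=C(t)$, and let $n\in\fg_C(k)$ be nilpotent. A point $x$ is fixed by $t\exp n$ if and only if $x\in X^C$ and $n\in\fh_x$. By Lemma \ref{lem:weil} and \eqref{eq:fix}, the coefficient of $\theta(t)^{-1}$ in \eqref{eq:DL} is therefore
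\[
\sum_{\sigma=(C(t),Z)\in\Sigma^F}\kappa(t|\cS_x/\cS_x^C)\,u(\sigma),
\]
where $x$ is any point of $Z(k)$.

Substitute \eqref{eq:mobius}. Each $F$-stable stratum $\sigma'$ whose layer contains $t$ lies above exactly one of these $\sigma$, and no other stratum occurs. By Lemma \ref{lem:signs}(2), the coefficient equals
\[
\sum_{\sigma'=(C',Z')\in\Sigma^F,\ t\in C'}\kappa_{\sigma'}(t)\,b(\sigma').
\]
Now multiply by $\theta(t)^{-1}$ and sum over $t$.
\end{proof}

\subsection{The sum over the Cartan subalgebra}

\begin{proposition}\label{prop:lie}
For $\sigma=(C,Z)\in\Sigma^F$ and $\eta\in\ft_\sigma^{\gen}(k)$,
\[
\epsilon_{G_C}\epsilon_T\,q^{-d_\sigma}|Y_{\sigma,\eta}(k)|=|A_C(k)|\,b(\sigma).
\]
\end{proposition}

\begin{proof}
Write $\bar G=G_C/A_C$ and $\bar T=T/A_C$. For $z\in\bar\fg(k)$ put
\[
\Phi(z)=q^{-\frac12\dim M_\sigma}\sum_{m\in M_\sigma(k)}\psi(\langle\mu_\sigma(m),z\rangle).
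\]
For fixed $(x,v)$, the covector $\zeta$ ranges over a torsor under $T_x^*Z$. The sum over $\zeta$ is zero unless $z$ vanishes at $x$. Hence
\[
\Phi(z)=\sum_{x\in Z(k),\ z\cdot x=0}\gamma(z|\cS_x^C).
\]

The number $|Y_{\sigma,\eta}(k)|$ equals $|\bar G(k)|^{-1}$ times the number of $m\in M_\sigma(k)$ with $\mu_\sigma(m)\in\bar G(k)\eta$. By Fourier inversion, it is $q^{\frac12\dim M_\sigma-\dim\bar G}$ times the left side of \eqref{eq:SK} for $\bar G$. Since $\epsilon_{\bar G}\epsilon_{\bar T}=\epsilon_{G_C}\epsilon_T$, we obtain
\begin{equation}\label{eq:lie}
\epsilon_{G_C}\epsilon_Tq^{-d_\sigma}|Y_{\sigma,\eta}(k)|=\sum_{y\in\bar\ft(k)}\frac{\psi(-\langle\eta,y\rangle)}{|\bar G_y(k)|}\sum_nQ_{\bar T}^{\bar G_y}(\exp n)\,\Phi(y+n).
\end{equation}

By Section \ref{sec:layers}, $\bar G_y=G_{C(y)}/A_C$. Dividing by $A_C$ changes neither the nilpotent elements nor the Green functions, and it divides the order of the group by $|A_C(k)|$. By Lemma \ref{lem:weil}, the coefficient of $\psi(-\langle\eta,y\rangle)$ in \eqref{eq:lie} is thus
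\[
|A_C(k)|\sum_{\sigma'\ge\sigma,\ C'=C(y)}\epsilon(\sigma,\sigma')\,u(\sigma').
\]
All strata here are $F$-stable. By \eqref{eq:mobius} and Lemma \ref{lem:signs}(1), this equals
\[
|A_C(k)|\sum_{\sigma''\ge\sigma,\ y\in\fa_{C''}/\fa_C}\epsilon(\sigma,\sigma'')\,b(\sigma'').
\]
Since $\eta$ is generic, the sum of $\psi(-\langle\eta,y\rangle)$ over $y\in(\fa_{C''}/\fa_C)(k)$ is zero unless $C''=C$. In that case $\sigma''=\sigma$, and the sum is $1$.
\end{proof}

\begin{remark}
Suppose that $\{1\}$ is a layer, and that $c_\sigma(\theta)=0$ for all strata whose layer has positive dimension. For sufficiently general $\eta$, the stacks $Y_{\sigma,\eta}$ of the remaining strata make up the inertia stack of $[\mu^{-1}(\eta)/T]$. So for such $\theta$ the multiplicity is a weighted orbifold point count of the single reduction $[\mu^{-1}(\eta)/T]$.
\end{remark}

\section{Cohomology of the reductions}\label{sec:coh}

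\subsection{Purity}
Let
\[
\rho_\sigma:[\mu_\sigma^{-1}(\ft_\sigma^{\gen})/(T/A_C)]\longrightarrow\ft_\sigma^{\gen}
\]
be the family of the stacks $Y_{\sigma,\eta}$. Cohomology has coefficients in $\Ql$, so the cohomology of a Deligne--Mumford quotient is that of its coarse space.

\begin{proposition}\label{prop:pure}
Each $Y_{\sigma,\eta}$ is empty or is a smooth Deligne--Mumford stack of pure dimension $2d_\sigma$. The sheaf $R^i\rho_{\sigma!}\Ql$ is geometrically constant, its stalks are pure of weight $i$, and it vanishes for $i<2d_\sigma$.
\end{proposition}

\begin{proof}
Replace $(G,X,\cS,\mathbb E,\Delta)$ by $(G_C/A_C,Z,\cS^C|_Z,\mathbb E^C,\Delta_C)$, and $k$ by a finite extension. We may then assume that $\sigma=(\{1\},X)$. Call a layer of positive dimension containing $1$ a \emph{special torus}. By Section \ref{sec:layers} we have:
\begin{itemize}
\item[$(*)$] If a point of $\cS\times\fg^*$ is fixed by a nontrivial subtorus of $T$, or is a zero of a nonzero element of $\ft$, then it is fixed by a special torus.
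\end{itemize}

\emph{Step 1: the generic fibres.} If a special torus $A$ fixes $(x,v,\eta)\in M$, then $\eta|_\fa=\mu_x(v)|_\fa=0$, so $\eta$ is not generic. Thus for generic $\eta$ the torus $T$ acts on the affine variety $\mu^{-1}(\eta)$ with finite \'etale stabilizers.

\emph{Step 2: extension to $\ft^*$.} Fix a Borel subgroup $B\supset T$, and let $\mathcal B$ be the flag variety. Let $\Omega$ be the variety of $(B',\zeta,v)\in\mathcal B\times\fg^*\times S$ such that $\zeta$ vanishes on the nilradical $\mathfrak n'$ of $\mathfrak b'$ and $\zeta|_\fh=\mu_S(v)$. Restriction of $\zeta$ to $\mathfrak b'/\mathfrak n'\cong\ft$ defines an $H$-invariant map $\rho:\Omega\to\ft^*$. Over regular elements, the pairs $(B',\zeta)$ form the variety $G/T\times\ft^*_{\rm reg}$. So the restriction of $[\Omega/H]$ to $\ft^{\gen}_\sigma$ is the family $\rho_\sigma$.

Choose $\lambda\in X^*(T)$ that defines an ample line bundle on $\mathcal B$ and is nontrivial on every special torus. The variety $\Omega$ is projective over $\fg^*\times S$. Let $\Omega^{ss}$ be its $H$-semistable locus for this line bundle.

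We claim that no point of $\Omega^{ss}$ is fixed by a nontrivial torus of $H$, or is a zero of a nonzero semisimple element of $\fh$. Otherwise, conjugate by $G$ so that $B'=B$ and the torus lies in $T$, or the element in $\ft$. The base point of $X$ is moved to some point $x$. By $(*)$, a special torus fixes the resulting triple $(x,v,\zeta)$, and it also fixes $B$. A conjugate of this torus therefore lies in $H$, fixes the original point, and acts nontrivially on the fibre of the line bundle. This contradicts semistability.

Closed orbits in $\Omega^{ss}$ have reductive stabilizers, which are finite by the claim. Hence all orbits in $\Omega^{ss}$ are closed, and all stabilizers are finite. The Lie algebra of a stabilizer is closed under Jordan decomposition. It has no nonzero semisimple element by the claim, and no nonzero nilpotent element by (b). So it is zero.

The fibres of $\rho$ are zero fibres of moment maps for $H$, on products of a twisted cotangent bundle of $\mathcal B$ with $S$. A moment map is smooth at the points whose stabilizer has zero Lie algebra. It follows that
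\[
\rho:\fM=[\Omega^{ss}/H]\longrightarrow\ft^*
\]
is a smooth family of Deligne--Mumford stacks, of relative dimension $2\nu+\dim S-2\dim H=2d_\sigma$.

Every point over a generic $\eta$ is semistable. Indeed, by the Hilbert--Mumford criterion \cite{GHH}, an unstable point has a limit under a nontrivial one-parameter subgroup of $H$. This limit lies in the same fibre and has infinite stabilizer, contrary to Step 1. Therefore $\fM$ extends the family $\rho_\sigma$.

\emph{Step 3: contraction.} Let $a\in\mathbb G_m$ act by $(B',\zeta,v)\mapsto(B',a^2\zeta,av)$. The coarse space of $\fM$ is projective over the affine cone $(\fg^*\times S)/\!/H$. Let $\mathfrak C$ be its fibre over the vertex. This is a projective variety. It lies over $0\in\ft^*$, because $\zeta$ is nilpotent on it.

For an equivariant complex on a contracted cone, the global cohomology is the stalk at the vertex \cite{Sp2}. By proper base change, the restriction maps
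\[
H^*(\fM)\to H^*(\fM_0)\to H^*(\mathfrak C)
\]
are isomorphisms. The weights of $H^i(\fM)$ are at least $i$ by smoothness, and at most $i$ because $\mathfrak C$ is projective \cite{De2}. So $H^i(\fM)$ is pure of weight $i$.

\emph{Step 4: constancy.} Let $0\ne\eta\in\ft^*(\bar k)$, and let $\fM'$ be the pullback of $\fM$ along the map $\mathbb A^1\to\ft^*$, $a\mapsto a^2\eta$. As in Step 3, $H^*(\fM)\cong H^*(\fM')\cong H^*(\fM_0)$. The complement of $\fM_0$ in $\fM'$ is $\fM_\eta\times\mathbb G_m$.

The normal bundle of $\fM_0$ in $\fM'$ is trivial. So the Gysin map $H^{i-2}(\fM_0)(-1)\to H^i(\fM')$ vanishes after restriction to $\fM_0$, and is therefore zero. We obtain exact sequences
\[
0\to H^i(\fM')\to H^i(\fM_\eta)\oplus H^{i-1}(\fM_\eta)(-1)\to H^{i-1}(\fM_0)(-1)\to0 .
\]
The weights of $H^{i-1}(\fM_\eta)(-1)$ exceed $i$, so $H^i(\fM')\to H^i(\fM_\eta)$ is injective. Summing dimensions over $i$ shows that it is bijective. Thus $H^*(\fM)\to H^*(\fM_\eta)$ is an isomorphism for every $\eta$.

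Put $r=\dim T$. Adjunction gives a morphism from $R\rho_!\Ql$ to the constant complex with value $R\Gamma_c(\fM)[2r](r)$. Its stalk at $\eta$ is Poincar\'e dual to the restriction map just considered, so it is an isomorphism. This proves constancy and purity. Finally, $Y_{\sigma,\eta}$ is smooth with affine coarse space, so $H^i_c(Y_{\sigma,\eta})=0$ for $i<2d_\sigma$ by Artin's vanishing theorem.
\end{proof}

From now on $H_c^i(Y_\sigma)$ denotes $H^0(\ft_\sigma^{\gen},R^i\rho_{\sigma!}\Ql)$. It is canonically isomorphic to $H_c^i(Y_{\sigma,\eta})$ for every generic $\eta$. In particular, whether $Y_{\sigma,\eta}$ is empty does not depend on $\eta$.

\subsection{The eigenvalues of Frobenius}

\begin{proposition}\label{prop:tate}
We have $H^i_c(Y_\sigma)=0$ for odd $i$. For sufficiently divisible $m$, all eigenvalues of $F^m$ on $H_c^{2i}(Y_\sigma)$ equal $q^{mi}$.
\end{proposition}

\begin{proof}
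We work over $k_m$, where $m$ runs through the multiples of a sufficiently divisible integer $m_0$. Then $T$ is split, all strata are rational, and all signs $\epsilon(\sigma,\sigma')$ are $1$. We first show that each $u(\sigma)$ is given by a fixed rational function of $q^m$.

The variety of pairs $(x,n)$ in \eqref{eq:u} has finitely many $G_C$-orbits, since the stabilizers of points of $Z$ are reductive. Consider one orbit, and let $e$ be the rank of $n$ on $\cS_x^C$.

Suppose that $e$ is odd. Multiplying $n$ by a non-square permutes the rational points of the orbit. It preserves the Springer fibre of $n$ and changes the sign of $\gamma(n|\cS_x^C)$. So the orbit contributes zero.

Suppose that $e$ is even. Choose a point $(x,n)$ of the orbit, with stabilizer $J$. We may assume that it is rational over $k_{m_0/2}$, and that $F^{m_0}$ acts trivially on $\pi_0(J)$. The rational orbits are indexed by the conjugacy classes of elements $a\in\pi_0(J)$. For suitable $m_0$, the rational orbit indexed by $a$ has the following properties.
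\begin{itemize}
\item The order of a rational stabilizer is a fixed polynomial in $q^m$.
\item The Green function is $\sum_iq^{mi}\tr(a,H^{2i}(\mathcal B_n))$, where $\mathcal B_n$ is the Springer fibre in $G_C$. This follows from Section \ref{sec:DL}.
\item The Gauss sum $\gamma$ is $q^{m\dim(\ker n)/2}$ times the determinant $\pm1$ of $a$ on the quadratic space $\cS_x^C/\ker n$. Here $\dim\ker n$ is even.
\end{itemize}
This proves the assertion about $u(\sigma)$. By \eqref{eq:mobius}, Proposition \ref{prop:lie} and the trace formula,
\[
\sum_i(-1)^i\tr(F^m,H_c^i(Y_\sigma))
\]
is also a fixed rational function of $q^m$.

Let $z=q^{m_0}$. Form the signed sum of the eigenvalues of $F^{m_0}$ in the group algebra of $\Ql^\times$. By linear independence of characters, its product with some nonzero polynomial in $[z]$ is a polynomial in $[z]$. The group algebra is free over the subalgebra generated by $[z]^{\pm1}$, which is a domain. So the signed sum is supported on integral powers of $z$. By purity, eigenvalues in different degrees cannot cancel, and those in degree $i$ have absolute value $z^{i/2}$. The proposition follows.
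\end{proof}

\section{Positivity of multiplicities}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm1}}
For $\sigma=(C,Z)$, define a nowhere vanishing function on $C^\circ$ by
\[
D_\sigma(t)=(-1)^m\det(1-t\,|\,\cS_x/\cS_x^C),\qquad 2m=\dim\cS_x/\cS_x^C,
\]
where $x$ is any point of $Z$. Let $\cK_\sigma$ be the pullback under $D_\sigma$ of the Kummer sheaf of $\xi$. Let $o_C$ be the line of functions on the set of positive systems of roots of $G_C$ that transform by the sign character of the Weyl group of $G_C$. Put
\[
\Lambda_\sigma(s)=H^0(C^\circ,\cL_s^{-1}\otimes\cK_\sigma)\otimes o_C .
\]

The normalizer of $T$ and the map $F$ permute the strata, the functions $D_\sigma$, the lines $o_C$ and the families $\rho_\sigma$. The connected group $T$ acts trivially on cohomology. The sheaf $\cL_s$ is canonically equivariant under its stabilizer, with trivial action on the stalk at $1$. This defines the action on $\bH^j(s)$. The vanishing of odd cohomology and assertion (2) follow from Proposition \ref{prop:tate}, since a power of $\phi$ is a power of $F$, and Frobenius acts on the lines $\Lambda_\sigma(s)$ with finite order.

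We have $(1-\alpha)(1-\alpha^{-1})=-\alpha^{-1}(1-\alpha)^2$. Hence $\cK_\sigma$ extends to a local system $\overline\cK_\sigma$ on $C$, whose translate to $A_C$ is the quadratic Kummer sheaf of $\beta_\sigma$. This proves (3).

For (1), let $\phi=wF$, and lift $w$ to the normalizer of $T$. This gives a Frobenius map $\phi$ on $G$ and on $M$. By Lang's theorem it is conjugate to $F$, and the conjugation takes $T$ to a maximal torus of type $w$. So Theorem \ref{thm:count} applies with $\phi$ in place of $F$, and with $\theta$ the trace function of $\cL_s$. Only the strata fixed by $\phi$ contribute to the trace on $\bH^j(s)$. We compare the factors for such a stratum.

By Propositions \ref{prop:pure} and \ref{prop:tate}, the trace of $\phi$ on $\bigoplus_{j\ge0}H_c^{2d_\sigma+2j}(Y_\sigma)(d_\sigma)$ is $q^{-d_\sigma}|Y_{\sigma,\eta_\sigma}(k)|$. The action of $\phi$ on $o_C$ is by $\epsilon_{G_C}\epsilon_T$.

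By Lemma \ref{lem:signs}(2), the trace function of $\overline\cK_\sigma$ agrees with $\kappa_\sigma$ on $C^\circ(k)$. By (d), this set contains more than half of the points of $C(k)$. Both functions transform by characters of $A_C(k)$ of order at most two, so they agree on all of $C(k)$. Thus $c_\sigma(\theta)$ is the average of the trace function of $\cL_s^{-1}\otimes\overline\cK_\sigma$. This average is zero if the sheaf is geometrically nontrivial, and is the trace of $\phi$ on its global sections otherwise. This proves (1). \qed

\subsection{Proof of Theorem \ref{thm2}}
Enlarge $K$ and $N$ so that $T$ is split and so that $\cL_s$, the strata and representatives of $W$ are defined over $R$. The spaces $\bH^j(s)$ are built from global sections of constructible sheaves on schemes of finite type over $R$. By generic base change \cite{De1}, after enlarging $N$ they are the stalks of lisse sheaves on $\operatorname{Spec}R$, with an action of $W_s$. So the character of $W_s$ on $\bH^j(s)$ does not depend on $k$, and Frobenius commutes with $W_s$.

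The Galois representation $\bH^j(s)(j)$ preserves a lattice. Enlarge $K$ so that the action on this lattice is trivial modulo $\ell$. The eigenvalues of Frobenius are then congruent to $1$ modulo $\ell$, and they are roots of unity by Theorem \ref{thm1}(2). Since $\ell$ is odd, they equal $1$. Theorem \ref{thm1}(1) becomes
\begin{equation}\label{eq:char}
\langle\Pi,R_{wF}(s)\rangle=\sum_jq^j\tr(w,\bH^j(s))\qquad(w\in W_s).
\end{equation}
Taking the inner product with the character of $E$ proves the theorem. \qed

\subsection{Branching, tensor products and orbits}

\begin{proof}[Proof of Corollary \ref{cor1}]
For (1), embed $H$ in $G\times H$ as the graph of $f$. By Frobenius reciprocity, the number in question is $\langle\Pi,\overline{R_{s,E}}\boxtimes R_{s',E'}\rangle$. The second argument is a uniform almost character of $G\times H$, so Theorem \ref{thm2} applies.

For (2), apply Theorem \ref{thm2} to the diagonal subgroup of $G^r$, with $S=0$. The diagonal torus $C\subset T^r$ is a layer, because the smallest layer containing it fixes the base point of $X$. Its connected centralizer is $T^r$, and the component of $X^C$ through the base point is $Z=T^r/C$. For $\sigma=(C,Z)$ we have $M_\sigma=T^*(T^r/C)$, so $Y_\sigma$ is a point. The stabilizer of $\sigma$ in $W^r$ is the diagonal copy of $W$, and it acts trivially on $\Lambda_\sigma(1)$. Thus $\bH^0(1)$ contains $\operatorname{Ind}_W^{W^r}1$, which gives the bound on the constant term.

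For (3), take $H=G$ and $S=V\oplus V^*$. Then $\omega_S=\mathbb C[V(k)]\otimes(\xi\circ\det_V)$, so the number of orbits is $\langle\Pi,\xi\circ\det_V\rangle$. The linear character $\xi\circ\det_V$ equals $R_{s,\mathrm{triv}}$, where $s$ is the $W$-invariant element $\det_V(-1)$ of $T^\vee$.
\end{proof}

\subsection{Irreducible constituents}

\begin{proof}[Proof of Corollary \ref{cor2}]
Suppose that $s\notin\operatorname{Supp}(M)$. By Theorem \ref{thm1}, $\Pi$ is orthogonal to every $R_\phi(s)$. The regular character is uniform \cite[\S7]{DL}. Hence the sum of $\pi(1)\pi$ over the series of $s$ is a linear combination of the $R_\phi(s)$. It follows that $\sum\pi(1)\langle\Pi,\pi\rangle=0$, so no member of the series occurs in $\Pi$.

Conversely, if $s\in\operatorname{Supp}(M)$, then some $\bH^j(s)$ is nonzero. So \eqref{eq:char} gives $\langle\Pi,R_F(s)\rangle>0$. This proves (1).

For (2), we use Lusztig's decomposition of almost characters \cite[Theorem 4.23]{Lu1}. The members of $\mathcal F$ are indexed by pairs $(g,\tau)$, where $g$ is an element of a finite group $\Gamma$, taken up to conjugacy, and $\tau$ is an irreducible character of $Z_\Gamma(g)$. Outside the exceptional families, the special representation $E$ satisfies
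\[
R_{s,E}=\sum_{(g,\tau)}\frac{\tau(1)}{|Z_\Gamma(g)|}\,\pi_{g,\tau}.
\]
Thus $P_{s,E}(q)$ is a linear combination of the multiplicities $\langle\Pi,\pi_{g,\tau}\rangle\ge0$, with positive coefficients independent of $q$. Both assertions follow.
\end{proof}

\begin{remark}
Every nonempty $Y_\sigma$ contributes to $\bH^{d_\sigma}(s)$ for some $s$. So the multiplicities of Deligne--Lusztig characters in $\Pi$ are bounded independently of $k$ if and only if every nonempty $Y_\sigma$ has dimension zero. In that case Theorem \ref{thm:count} is a finite sum of roots of unity. This explains the combinatorial form of the known results on the theta correspondence and the Gan--Gross--Prasad problem.
\end{remark}

\begin{example}
Consider the dual pair $G=H=\GL_n\times\GL_m$, with $S=T^*\mathrm{Mat}_{n\times m}$. The layers correspond to the set partitions of the $n+m$ coordinates $x_i,y_j$ of $T$. A block of size $(a,b)$ contributes a factor $\GL_a\times\GL_b$ to $G_C$, with moment map $(P,Q)\mapsto(PQ,-QP)$. The matrices $PQ$ and $QP$ have the same nonzero eigenvalues. So a generic $\eta$ is attained only if every block has size $(1,0)$, $(0,1)$ or $(1,1)$.

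The strata that contribute are therefore the partial matchings $\mathfrak m$ between the $x_i$ and the $y_j$. The torus $A_{\mathfrak m}$ is defined by $x_i=y_j$ for $(i,j)\in\mathfrak m$, and the reduction is a point. After removing the quadratic twist from $\omega_S$, Theorem \ref{thm:count} reads
\[
\langle\mathbb C[\mathrm{Mat}_{n\times m}(k)],R_T^\theta\rangle=\#\{\mathfrak m:F\mathfrak m=\mathfrak m,\ \theta|_{A_{\mathfrak m}(k)}=1\}.
\]
In the dual torus, the condition says that matched eigenvalues are inverse to each other and that unmatched eigenvalues are $1$. This is the compatibility of the theta correspondence with Lusztig series.
\end{example}

\end{document}
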